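\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\n}{\mathbf n}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\er}{\varepsilon_r}

\begin{document}

\title{\bf Normalized solutions to Schr\"odinger equations on unbounded domains and a converse of the Esteban--Lions theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We determine the domains on which the mass supercritical problem
\[
-\Delta u+\la u=|u|^{q-2}u+\beta|u|^{p-2}u,\quad u\in H^1_0(\Om),\quad \int_\Om u^2dx=\al,
\]
is solvable. Here $N\ge3$, $2+\frac4N<q<2^*$, $2<p<q$, $\beta\in\R$, and $\Om\subset\R^N$ is any $C^2$ domain, with no assumption at infinity. If a one-parameter group of rigid motions moves $\Om$ strictly into itself, there is no solution. In every other domain there are infinitely many solutions for every $\al>0$. For all $2<q<2^*$ the same condition decides whether $-\Delta u+u=|u|^{q-2}u$ has a nontrivial solution in $H^1_0(r\Om)$ for large $r$. Thus the obstruction of Esteban and Lions, extended from translations to screw motions, is the only one. An example shows that the analogous alternative for normalized solutions fails when the walls are replaced by a potential.
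\end{abstract}

\section{Introduction and main results}
The nonlinear Schr\"odinger equation
\[
i\partial_t\Psi+\Delta\Psi+f(\Psi)=0\quad\text{in }\R\times\Om,\qquad\Psi=0\quad\text{on }\R\times\partial\Om,
\]
with $f(e^{i\theta}u)=e^{i\theta}f(u)$, describes light in a waveguide or a condensate confined by hard walls. The real profile $u$ of a standing wave $e^{i\la t}u(x)$ solves
\begin{equation}\label{eq}
-\Delta u+\la u=f(u),\qquad u\in H^1_0(\Om).
\end{equation}
One may fix the frequency $\la$, or treat it as an unknown and fix the conserved mass
\begin{equation}\label{mass}
\int_\Om u^2dx=\al .
\end{equation}
In the second case one speaks of normalized solutions. They are the critical points of $E(u)=\int_\Om(\frac12|\nabla u|^2-F(u))dx$ under the constraint \eqref{mass}, where $F(t)=\int_0^tf$.

\vskip0.1in
For mass supercritical $f$ the theory in $\R^N$ rests on dilations; see Jeanjean \cite{J}, Bartsch and de Valeriola \cite{BV}, and Soave \cite{S1} for combined powers. On bounded domains, solutions of small mass were found in \cite{NTV,PV,GW,SZ}. Every mass is attained in rectangles \cite{PV} and, by a recent result of Soave \cite{S2}, in balls. Bartsch, Qi and Zou \cite{BQZ} obtained positive solutions with a potential and combined powers on $r\Om$, for $\Om$ bounded and convex and $r$ large, and conjectured that convexity is inessential. This raises the question of which property of the domain \emph{is} essential.

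\vskip0.1in
For unbounded domains the question is classical even at fixed frequency. Esteban and Lions \cite{EL} showed that \eqref{eq} has only the trivial solution if a constant vector $X$ satisfies $X\cdot\n\ge0$ and $X\cdot\n\not\equiv0$ on $\partial\Om$, where $\n$ is the outer unit normal. Existence has been proved in particular classes, among them exterior domains \cite{BC,BL} and periodic domains and some of their perturbations \cite{LTW}. The variational proofs use a description of $\Om$ at infinity. Spike solutions at large frequency are tied to the distance function of the boundary \cite{NW}, which need not have any critical point. We know of no published necessary and sufficient condition, for either problem.

\vskip0.1in
In the present paper we give such a condition. Throughout, $N\ge3$, $2^*=\frac{2N}{N-2}$, and $\Om\subset\R^N$ is a connected open set with $C^2$ boundary. No uniformity of the boundary is required, and $\Om=\R^N$ is allowed. We assume:
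\begin{itemize}
\item[$(f_0)$] $f\in C^1(\R)$ is odd, and there are $2<p\le q<2^*$ with $f'(t)=O(|t|^{p-2})$ as $t\to0$ and $f'(t)/t^{q-2}\to q-1$ as $t\to\infty$.
\end{itemize}
This covers $|u|^{q-2}u+\beta|u|^{p-2}u$ for $p<q$ and every $\beta\in\R$. Let $\mathfrak g$ be the space of Killing fields $X(x)=Ax+a$, where $A^T=-A$ and $a\in\R^N$, and let $e^{tX}$ be the flow of $X$. Our condition on the domain is:
\begin{itemize}
\item[$(K)$] If $X\in\mathfrak g$ and $X\cdot\n\ge0$ on $\partial\Om$, then $X\cdot\n\equiv0$.
\end{itemize}

\begin{thm}\label{main}
Assume $(f_0)$ with $q>2+\frac4N$. Then the following hold:
\begin{itemize}
\item[\rm(i)] If $(K)$ fails, then \eqref{eq}--\eqref{mass} has no solution for any $\al>0$.
\item[\rm(ii)] If $(K)$ holds, then for every $\al>0$ it has a sequence of sign-changing solutions $(\la_n,u_n)$ with $\la_n\to\infty$ and $E(u_n)\to\infty$.
\end{itemize}
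\end{thm}

\begin{remark}\rm
a) A field $X$ violates $(K)$ exactly when $e^{-tX}\Om\subsetneq\Om$ for $t>0$. Hence $(K)$ holds if $\Om$ or its complement has finite volume. A convex domain satisfies $(K)$ if and only if it is the product of a bounded convex set and a linear subspace.

b) A field with a zero has a recurrent flow and cannot violate $(K)$. So $(K)$ holds whenever $\R^N\setminus\Om$ has a bounded component, for instance in a half-space with an arbitrary hole. Indeed, by the divergence theorem $X$ is tangent to the boundary of the hole, and therefore has a zero. It also holds whenever $\Om=-\Om$: if $Ax+a$ violated $(K)$, so would $Ax-a$ and their sum.

c) Translations do not suffice in $(K)$, as one sees from a thin tube of increasing thickness around a helix. Sign changes cannot be avoided in (ii), since for a pure power in a ball the positive solutions have bounded mass \cite{NTV}.
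\end{remark}

Next we consider prescribed frequency.

\begin{thm}\label{freq}
Assume $(f_0)$. The following are equivalent:
\begin{itemize}
\item[\rm(i)] $\Om$ satisfies $(K)$.
\item[\rm(ii)] Equation \eqref{eq} has a nontrivial solution for some $\la\in\R$.
\item[\rm(iii)] For every $k\ge1$ and all $\la\ge\la(k)$, it has $k$ nontrivial solutions with distinct masses.
\end{itemize}
In particular, for $2<q<2^*$ the equation $-\Delta u+u=|u|^{q-2}u$ has a nontrivial solution in $H_0^1(r\Om)$ for all large $r$ if $(K)$ holds, and for no $r>0$ otherwise.
\end{thm}

Once $(K)$ holds, the domain places no restriction on where the mass lies.

\begin{thm}\label{shape}
Let $\rho$ be any Borel probability measure on $\Om$. The solutions in Theorem~\ref{main}(ii) can be chosen so that $u_n^2\,dx$ converges weakly to $\al\rho$.
\end{thm}

Normalized solutions with a potential $V$ are studied in \cite{BMRV,BQZ,CJ,HIJ}. In $\R^N$ the counterpart of $(K)$ is:
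\begin{itemize}
\item[$(K_V)$] If $X\in\mathfrak g$ and $X\cdot\nabla V\ge0$, then $X\cdot\nabla V\equiv0$.
\end{itemize}
Our last theorem shows that Theorem~\ref{main} does not carry over.

\begin{thm}\label{pot}
Let $2+\frac4N<q<2+\frac4{N-1}$. There is a bounded smooth $V$ satisfying $(K_V)$ such that, for all small $\al>0$, no pair $(\la,u)\in\R\times H^1(\R^N)$ solves
\begin{equation}\label{eqV}
-\Delta u+V(x)u+\la u=|u|^{q-2}u,\qquad\|u\|_2^2=\al .
\end{equation}
\end{thm}

Our solutions consist of many spikes placed along the segments of a network. Spikes of equal sign attract each other and spikes of opposite sign repel each other, so the network can behave like a rigid body. The boundary repels this body. Condition $(K)$ lets us shape it so that it cannot escape, and it must then have an equilibrium position.

Finite energy solutions built on balanced networks are due to Musso, Pacard and Wei \cite{MPW} and Ao, Musso, Pacard and Wei \cite{AMPW}, following the work of Kapouleas \cite{Ka} on constant mean curvature surfaces. Spikes were used to prescribe the mass in \cite{AW,PPVV}. We also borrow the stiffness form of a stressed framework \cite{CW} and the idea of holding a body by finitely many frictionless contacts \cite{MSS}. Two further devices are needed here. A hierarchy of ever weaker bonds lets a rigid network grow through an arbitrary domain. A system of concentric layers gives it diameter of order $r$ with only $r^s$ spikes, however small $s>0$ is. This is what reaches every mass when $q$ is close to $2+\frac4N$.

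\vskip0.1in
In Section 2 we construct the networks. In Section 3 we turn them into solutions and prove Theorems \ref{main}, \ref{freq} and \ref{shape}. Section 4 contains the proof of Theorem~\ref{pot}. The letters $c,C,\gamma$ denote positive constants which do not depend on the large parameter $r$ and may change from line to line.

\section{Networks of spikes in large domains}

\subsection{A network that cannot escape}
Every network will start from the following polytope.

\begin{lemma}\label{poly}
There is an $N$-dimensional convex polytope $\mathcal P$, whose vertices $\theta_a$ are unit vectors with algebraic coordinates, such that:
\begin{itemize}
\item[\rm(i)] All edges have the same length $\ell<1$, and adjacent edges form angles of at least $\frac\pi2$.
\item[\rm(ii)] The graph Laplacian $(\mathcal L\zeta)_a=\sum_{b\sim a}(\zeta_a-\zeta_b)$ has an eigenvalue $\kappa$ whose eigenspace is spanned by the $N$ coordinates of $(\theta_a)$, and $\omega:=\kappa/\ell>1$.
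\item[\rm(iii)] There is a basis of $\R^N$ consisting of a vertex $m_1$ and midpoints $m_2,\dots,m_N$ of edges with directions $\tau_2,\dots,\tau_N$, such that for $i\ge2$ the vectors $m_{i-1},m_i,\tau_i$ are linearly independent and $|m_{i-1}\cdot m_i|<\frac13|m_{i-1}||m_i|$.
\end{itemize}
\end{lemma}

\begin{proof}
We give coordinates before scaling to the unit sphere.

For $N=3$ take the dodecahedron whose vertices are $(\pm1,\pm1,\pm1)$ and the cyclic permutations of $(\pm g,\pm g^{-1},0)$, where $g=\frac{1+\sqrt5}2$. Then $\ell=2/(g\sqrt3)$ and $\kappa=3-\sqrt5$. This eigenvalue has multiplicity three \cite{BCN}. Put $m_1=(g,g^{-1},0)$, $m_2=(0,0,g)$, $m_3=(g,0,0)$. The two edges are parallel to the first and second axis, respectively.

For $N=4$ take the product of two regular hexagons with vertices $e^{ik\pi/3}$. Then $\ell=1/\sqrt2$ and $\kappa=1$. The hexagon has spectrum $0,1,1,3,3,4$, so the multiplicity is four. With $h=\sqrt3/2$ put $m_1=(1,0,\frac12,h)$, $m_2=(0,h,1,0)$, $m_3=(1,0,0,-h)$, $m_4=(0,h,-1,0)$. The three edges are parallel to the first, third and first axis.

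For $N\ge5$ take $[-1,1]^N$. Then $\ell=2/\sqrt N$, and $\kappa=2$ has multiplicity $N$. Let $m_1=(1,\dots,1)$, and let $m_2$ be a midpoint whose coordinates have sum $0$ or $1$. Suppose $m_i$ has been chosen, $2\le i<N$. By symmetry assume $m_i=(0,1,\dots,1)$. Each midpoint $(\pm1,x')$ for which the coordinates of $x'$ have sum $0$ or $1$ has the two properties required of $m_{i+1}$ relative to $m_i$. Together with $m_i$ these points span $\R^N$, so one of them is independent of $m_1,\dots,m_i$.
\end{proof}

After a translation we have $\overline B_R(0)\subset\Om$ for some $R>0$. The \emph{wheel} consists of the edges of $R\mathcal P$ and the spokes $[0,R\theta_a]$. A \emph{network} is a finite union of segments, called \emph{rods}, obtained from the wheel by repeating two operations. Call a point \emph{regular} if it is interior to one rod and lies on no other. We may add
\begin{itemize}
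\item a \emph{chord} $[x,x']$ joining two regular points, or
\item a \emph{star}, consisting of legs $[z,x_i]$, $i=0,\dots,N$, which join a new \emph{apex} $z$ to affinely independent regular points.
\end{itemize}
We call these regular points the \emph{feet}. The new rods must lie in $\Om$ and meet the old network only at their feet. At each foot we require
\begin{equation}\label{angle}
|e\cdot\tau|<\tfrac13,
\end{equation}
where $e$ and $\tau$ are the unit directions of the new and the old rod. For a star write $x_i-z=L_ie_i$ with $|e_i|=1$, and let $b_i$ be the barycentric coordinates of $z$ with respect to the feet. We require
\begin{gather}
e_i\cdot e_j<\tfrac12\quad(i\ne j),\label{legs}\\
b_i\ne0\quad\text{for all }i,\qquad\textstyle\sum b_iL_i^2\ne0 .\label{generic}
\end{gather}
Up to a factor, $\sum b_iL_ie_i=0$ is the only linear relation among the $e_i$. Multiplying it by $\eta$, we see that for $\eta\in\R^N$ and $t\in\R$,
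\begin{equation}\label{starinv}
e_i\cdot\eta=tL_i\ \text{ for all }i\quad\Longrightarrow\quad t=0,\ \eta=0.
\end{equation}
In particular $\sum b_ie_i\otimes e_i$ is invertible, since a vector $\eta$ in its kernel satisfies $b_i\,e_i\cdot\eta=t\,b_iL_i$ for some $t$.

Since $N\ge3$, old rods are easy to avoid.
\begin{itemize}
\item[(A)] Let $x,x'$ be regular points on rods with directions $\tau,\tau'$. Suppose that $[x,x']\subset\Om$ satisfies \eqref{angle} and that $x'-x,\tau,\tau'$ are linearly independent. Then almost every nearby pair of points on these rods is joined by a chord. Indeed, the open segments joining two skew lines are disjoint, and their ends depend smoothly on a point of the segment. So a given rod meets only a null set of them.
\item[(B)] Let $x_0,\dots,x_N$ be affinely independent regular points. Almost every $z$ for which the legs lie in $\Om$ and satisfy \eqref{angle} and \eqref{legs} is the apex of a star. Indeed, if $(x_i,z]$ meets a given rod, then $z$ lies in a fixed $2$-plane. Moreover $b_i$ and $\sum b_iL_i^2=\sum b_i|x_i|^2-|z|^2$ are nonzero polynomials in $z$.
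\end{itemize}

Call $(x,\tau)\in\Om\times S^{N-1}$ \emph{attainable} if every network has extensions containing a rod which passes arbitrarily close to $x$ with direction arbitrarily close to $\tau$. The set of attainable pairs is relatively closed. By successive extensions, finitely many attainable pairs can be approximated in a single network.

\begin{lemma}\label{reach}
Every pair $(x,\tau)\in\Om\times S^{N-1}$ is attainable.
\end{lemma}

\begin{proof}
Let $O$ be the interior of the set of points at which all directions are attainable. Since $2(N-1)\ge N+1$, every hyperplane through $0$ contains $N+1$ unit vectors with pairwise nonpositive scalar products, and one of them may be prescribed.

{\bf Step 1.} Suppose that every point of an open ball $B\subset\Om$ has an attainable direction at distance less than $\frac14$ from a fixed unit vector $e$. We claim that $B\subset O$. Given $z\in B$ and a unit vector $e_0\perp e$, choose $e_0,\dots,e_N\in e^\perp$ as above. For small $\delta$, perturb the points $z+\delta e_i\in B$ to make them affinely independent, and extend a given network by rods approximating their attainable pairs. By (B), $(z,e_0)$ is attainable. Now repeat the argument with $e_0$ in place of $e$. Every direction is orthogonal to some $e_0\perp e$, and the claim follows.

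{\bf Step 2.} For small $t_1,\dots,t_N>0$ put $z_1=t_1Rm_1$ and $z_i=(1-t_i)z_{i-1}+t_iRm_i$. The point $z_1$ lies on a spoke, and $Rm_i$ lies on an edge orthogonal to $m_i$ for $i\ge2$. By Lemma~\ref{poly}(iii), (A) and induction, the direction of $Rm_i-z_{i-1}$ is attainable at $z_i$. The map $t\mapsto z_N$ is a local diffeomorphism at $0$. Hence Step 1 gives $O\neq\emptyset$.

{\bf Step 3.} If $O\ne\Om$, then by connectedness there is a ball $B\subset O$ with a boundary point $z\in\Om\setminus O$. Tilting $N+1$ tangent vectors slightly inwards, we find affinely independent points $x_0,\dots,x_N\in B$ near $z$ whose directions from $z$ satisfy \eqref{legs}. At $x_i$ a direction orthogonal to $x_i-z$ is attainable. By (B), every point near $z$ has an attainable direction close to that of $x_0-z$. Step 1 gives $z\in O$, a contradiction.
\end{proof}

A \emph{ladder} of a network is a set $\bigcup_{0\le t\le t_0}[x+t\tau,x'+t\tau']$ with $t_0>0$, where $x,x',\tau,\tau'$ are as in (A) and each of these segments could be added as a chord. Let $\mathfrak h\subset\mathfrak g$ consist of the fields tangent to $\partial\Om$. Fix a complementary subspace $\mathfrak m$ with a scalar product, and put
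\[
\phi_{Z,t}(x)=e^Z(x/t)\qquad(Z\in\mathfrak m,\ t>0).
\]

\begin{lemma}\label{cage}
Assume $(K)$, and let $B^1,\dots,B^n$ be disjoint open balls in $\Om$. There are a network $\cN_0$, ladders $\Sigma_l\subset B^l$ and small $\delta_0,\delta_1>0$ with the following property. Put $\cN=\cN_0\cup\bigcup\Sigma_l$. If $|Z|\le\delta_0$, $|t-1|\le\delta_1$ and $\phi_{Z,t}(\cN)\subset\overline\Om$, then:
\begin{itemize}
\item[\rm(i)] $|Z|<\delta_0$ and $\phi_{Z,t}(\Sigma_l)\subset B^l$.
\item[\rm(ii)] Every point of $\phi_{Z,t}(\cN)\cap\partial\Om$ is the image of an apex. At such a point $Z\cdot\n>0$, and the images of the legs point transversally into $\Om$.
\end{itemize}
\end{lemma}

\begin{proof}
By $(K)$ and compactness of the unit sphere of $\mathfrak m$, there are finitely many $z_j\in\partial\Om$ with
\begin{equation}\label{span}
\max_jZ(z_j)\cdot\n(z_j)\ge c|Z|\quad\text{for all }Z\in\mathfrak m .
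\end{equation}
(If $\Om=\R^N$, then $\mathfrak m=0$ and no $z_j$ is needed.) Let $\mathsf d$ be the signed distance to $\partial\Om$, positive in $\Om$. As in Step 3 above, choose near each $z_j$ affinely independent points of $\Om$ whose directions from $z_j$ satisfy \eqref{legs}. We take them so close to $z_j$ that $\mathsf d$ has positive derivative along the segments from $z_j$ to these points.

By Lemma~\ref{reach} there is a network with rods passing near all these points, almost orthogonally to the segments. We may assume that it also contains a pair $x,x'$ as in (A) near the center of each $B^l$. Now let $\delta>0$ be small. By (B) we add, for each $j$, a star with apex $a_j=z_j-\delta\n(z_j)+O(\delta^2)$. This is $\cN_0$. By (A) a chord could be added near the center of each $B^l$. The same is then true of all nearby chords, and we obtain $\Sigma_l$.

Put $\delta_1=\delta^2$. Since $\mathsf d$ is $C^2$ near $z_j$,
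\[
\mathsf d(\phi_{Z,t}(a_j))=\delta-Z(z_j)\cdot\n(z_j)+O(\delta^2+|Z|^2).
\]
These numbers are nonnegative by assumption. If $\delta_0$ is small, independently of $\delta$, then \eqref{span} gives $|Z|\le C\delta$. For small $\delta$ this proves (i), and shows that only the last stars can touch $\partial\Om$. Since $\mathsf d$ increases along their legs, they touch only at an apex. There $Z\cdot\n=Z(z_j)\cdot\n(z_j)+O(\delta^2)=\delta+O(\delta^2)>0$.
\end{proof}

\subsection{Placing the spikes}
Let $G$ be the fundamental solution of $-\Delta+1$ in $\R^N$. The force between two spikes will be given by
\[
\Phi(z)=-\nabla G(z)=\psi(|z|)\hat z,\qquad\hat z=z/|z| .
\]
Here $\psi(d)=c\,d^{1-N/2}K_{N/2}(d)\asymp d^{(1-N)/2}e^{-d}$ as $d\to\infty$. The asymptotic expansion of the Bessel function gives
\begin{equation}\label{dphi}
\Phi'(z)=\frac{\psi(|z|)}{|z|}\big(\mathrm{Id}-\Lambda(|z|)\,\hat z\otimes\hat z\big),\qquad
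\Lambda(d):=1-\frac{d\psi'(d)}{\psi(d)}=d+\frac{N+1}2+o(1).
\end{equation}
Define $d'$ by $\psi(d')=\omega\psi(d)$. Then $d'-d$ and $\Lambda(d')-\Lambda(d)$ both tend to $-\log\omega$.

For vector fields $\zeta=(\zeta_a)$ on the vertices of $\mathcal P$ and real parameters $\Lambda,\Lambda'$, consider the quadratic forms
\[
K(\zeta)=\sum_{\text{edges }ab}\Big(|\zeta_a-\zeta_b|^2-\Lambda\big(\tau_{ab}\cdot(\zeta_a-\zeta_b)\big)^2\Big),\qquad
S(\zeta)=\sum_a\big(|\zeta_a|^2-\Lambda'(\theta_a\cdot\zeta_a)^2\big),
\]
where $\tau_{ab}=(\theta_a-\theta_b)/\ell$. Put $H(\xi,\xi')=\frac12K(\xi)-K(\xi')-\kappa S(\xi-\xi')$. We identify forms with symmetric matrices.

\begin{lemma}\label{det}
Let $\Lambda\to\infty$ and $\Lambda'-\Lambda\to-\log\omega$.
\begin{itemize}
\item[\rm(i)] The kernel of $H$ is $\cK_0=\{(X(2\theta_a),X(\theta_a))_a:X\in\mathfrak g\}$, and on $\cK_0^\perp$ its inverse is $O(\Lambda^C)$.
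\item[\rm(ii)] If $\vartheta\asymp\Lambda^{-\iota}$ with $\iota>0$ irrational, then $K-\kappa(1+\vartheta)S$ has an inverse of size $O(\Lambda^C)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) With $\zeta=\xi-\xi'$ and $\eta=2\xi'-\xi$ we have $H=(K-\kappa S)(\zeta)-\frac12K(\eta)$. The space $\cK_0$ corresponds to constant $\eta$ and $\zeta_a=A\theta_a$ with $A^T=-A$. It lies in the kernel for all $\Lambda,\Lambda'$.

We first show that it is the whole kernel when $(\Lambda,\Lambda')=(t,-t)$ with small $t>0$. In this case the kernel of $K$ consists of the constants, and
\[
K-\kappa S=\mathcal L-\kappa-tQ,\qquad Q(\zeta)=\sum\big(\tau_{ab}\cdot(\zeta_a-\zeta_b)\big)^2+\kappa\sum(\theta_a\cdot\zeta_a)^2 .
\]
The kernel of $\mathcal L-\kappa$ consists of all fields $(A\theta_a)$. If $Q$ vanishes on such a field, then $(A+A^T)\theta_a$ is orthogonal to $\theta_a$ and to its neighbors. These span $\R^N$, so $A+A^T=0$. Thus $Q$ is positive definite on this kernel modulo the skew fields, and first order perturbation theory gives the assertion.

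Hence $\det H|_{\cK_0^\perp}=\sum_j\Lambda^jp_j(\Lambda'-\Lambda)$, where the polynomials $p_j$ have algebraic coefficients and are not all zero. The number $\omega\ne1$ is algebraic, so $\log\omega$ is transcendental by the Hermite--Lindemann theorem. Therefore no nonzero $p_j$ vanishes at $-\log\omega$. The determinant is thus bounded away from zero, and Cramer's rule applies.

(ii) The determinant has the form $\sum_{j,k}\Lambda^j\vartheta^kp_{jk}(\Lambda'-\Lambda)$, again with algebraic coefficients. It is not the zero polynomial, since its top coefficient in $\vartheta$ is $\det(-\kappa S)$. The exponents $j-k\iota$ are distinct, so one term dominates, and we conclude as before.
\end{proof}

Fix $\cN$ as in Lemma~\ref{cage}, numbers $0<s<2$ and $k_0>0$, and weights $\rho_l>0$ with sum $1$. Choose $\nu$ with
\begin{equation}\label{nu}
\max\{0,1-s\}<\nu<1-\tfrac s2,\qquad\text{and put}\quad D=r^\nu .
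\end{equation}
For large $r$ we now construct points $y_i^0$, $i\in I$, called \emph{spikes}, with signs $\sigma_i=\pm1$. They divide certain segments into \emph{bonds} of equal length. The ends of each segment are positive spikes. On a segment in \emph{tension} all spikes are positive. On a segment in \emph{compression} the signs alternate, so the number of bonds is even. The segments are created in a bounded number of generations.

Choose $0<\nu_0<\dots<\nu_J=\nu$ with $J\ge1$, such that $\nu_0$ and all $\nu_j-\nu_{j-1}$ are less than $1-\nu$, and all $\nu_{j-1}/\nu_j$ are irrational. Let $m=Rr^{1-\nu}+O(1)$ be an even integer.

\vskip0.05in
{\bf The core.} As $d$ runs through $[r^{\nu_0},2r^{\nu_0}]$, the number $\ell md'/d=\ell m-\ell m(\log\omega+o(1))/d$ varies by an amount tending to infinity. Choose $d$ so that it is an even integer, and put $R_0=2md'$. The first generation consists of
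\begin{itemize}
\item the edges of $R_0\mathcal P$, in tension with bond length $d$;
\item the edges of $\frac12R_0\mathcal P$, in compression with bond length $d$;
\item the spokes $[\frac12R_0\theta_a,R_0\theta_a]$, in compression with bond length $d'$.
\end{itemize}

{\bf The layers.} Let $1\le j\le J$, and suppose $R_{j-1}\asymp mr^{\nu_{j-1}}$. We have
\[
\ell(R_{j-1}+md')/d=\ell m+\ell(1+o(1))R_{j-1}/d,\qquad R_{j-1}/r^{\nu_j}\to\infty .
\]
So the left side is an integer for some $d=(1+o(1))r^{\nu_j}$. Put $R_j=R_{j-1}+md'$. The next generation consists of the edges of $R_j\mathcal P$, in tension with bond length $d$, and the spokes $[R_{j-1}\theta_a,R_j\theta_a]$, in compression with bond length $d'$. Since $R_J=(R+o(1))r$ and $R_{J-1}=o(r)$, the structure built so far, divided by $r$, converges to the wheel.

\vskip0.05in
{\bf Chords and stars.} Each chord or star of $\cN_0$ is one generation, in the order of construction. The ladders form the last generation. To these generations we assign strictly increasing constants $h\in(1,\frac32)$. For each foot $x$ we take a positive spike $Y$ on the corresponding earlier segment, with $Y/r\to x$. A chord is put in tension with bond length $(h+o(1))D$.

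For a star with apex $z$ choose even integers $n_i=rL_i/(hD)+O(1)$. For $(\tilde z,t)$ near $(z,1)$, compute $\tilde b_i$ and $\tilde L_i$ from the apex $\tilde z$ and the feet $Y_i/r$. Define $\tilde d_i=thD+O(1)$ by
\begin{equation}\label{starforce}
\psi(\tilde d_i)=|\tilde b_i|\,\tilde L_i\,\psi(thD).
\end{equation}
The $N+1$ equations $\tilde L_i=n_i\tilde d_i/r$ converge uniformly to $|x_i-\tilde z|=tL_i$. By \eqref{starinv} the limit system has the nondegenerate zero $(z,1)$. By degree theory the equations have solutions $(\tilde z,t)\to(z,1)$. We place the apex at $r\tilde z$ and give the $i$th leg $n_i$ bonds, in tension if $b_i>0$ and in compression if $b_i<0$.

\vskip0.05in
{\bf Ladders.} We fill $r\Sigma_l$ approximately with $M_l$ chords in tension, of bond length $(h+o(1))D$. Their feet are positive spikes, equally spaced up to $O(D)$ on the two segments concerned. These chords carry $(c_l+o(1))M_lr/D$ spikes, with a constant $c_l>0$. Choose $M_l\asymp r^{s+\nu-1}$ so that this number is $(\rho_lk_0+o(1))r^s$. By \eqref{nu} we have $M_l\to\infty$ and $r/M_l\gg D$.

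\vskip0.1in
All other generations contain $O(r^{1-\nu})=o(r^s)$ spikes. Hence
\begin{equation}\label{count}
\#I=(k_0+o(1))r^s,
\end{equation}
a fraction $\rho_l+o(1)$ of the spikes lies within $o(r)$ of $r\Sigma_l$, and the sets $\{y_i^0/r\}$ converge to $\cN$ in the Hausdorff distance.

A spike belongs to the generation in which it is created. Its \emph{partners} are its neighbors along segments of that generation. Thus a foot is a partner of the first spike on a chord, but not conversely. Let $d_i$ be the distance from $y_i^0$ to its nearest partner, and put
\[
\mathcal F_i(y)=\frac1{\psi(d_i)}\sum_{k\text{ partner of }i}\sigma_i\sigma_k\Phi(y_k-y_i),\qquad y\in(\R^N)^I .
\]
Let $\cK\subset(\R^N)^I$ consist of the vectors which, for some $X\in\mathfrak g$, equal $X(y_i^0)$ at the vertices of the two polytopes of the core and vanish elsewhere. Let $\Pi$ be the orthogonal projection onto $\cK^\perp$.

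\begin{thm}\label{model}
For large $r$ the following hold:
\begin{itemize}
\item[\rm(i)] $r^\gamma\le d_i\le\frac32D$. The partners of $y_i^0$ are at distance $d_i+O(1)$ from it, and all other spikes are at distance at least $d_i+r^\gamma$.
\item[\rm(ii)] $\mathcal F(y^0)=0$.
\item[\rm(iii)] The map $\mathcal A=\Pi\mathcal F'(y^0):\cK^\perp\to\cK^\perp$ is invertible, and $\|\mathcal A^{-1}\|\le r^C$.
\end{itemize}
\end{thm}

\begin{proof}
(i) Only the last assertion needs proof. It is clear for two spikes on the same segment. We go through the other cases.

Segments of one generation meet at angles with cosine at most $\frac12-c$, and their bond lengths are $d+O(1)$ for a common $d$. For an edge and a spoke the cosine is $\pm\ell/2$. Spikes $k,l\ge1$ bonds away from the common end are at distance at least $(1+c)d$, because $k^2+l^2-kl\ge kl$.

At a foot, let $d$ be the new and $\bar d$ the old bond length, so that $\frac23+c<\bar d/d<1-c$. Consider the $l$th new spike, $l\ge1$, and an old spike $k\ge1$ bonds away from the foot. By \eqref{angle} their squared distance is at least
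\[
l^2d^2+k^2\bar d^{\,2}-\tfrac23kl\,d\bar d\ge(1+c)d^2 .
\]
The foot itself is at distance at least $d>(1+c)\bar d$ from the new spikes.

A spike of the $j$th layer on a spoke has the form $(R_{j-1}+ld')\theta_a$ with $l\ge1$. An older spike $y\ne R_{j-1}\theta_a$ lies in $R_{j-1}\mathcal P$. Taking the scalar product with $\theta_a$, we see that their distance is at least $d'+c|y-R_{j-1}\theta_a|\ge d'+cr^{\nu_0}$. Moreover $d'$ is much larger than all older bond lengths. Different spokes of this layer are at distance at least $cR_{j-1}\gg d'$.

For two chords of one ladder, take a linear form which vanishes on the direction of the first chord and equals $1$ on the directions of the two supporting segments. Its norm can be kept bounded, and it shows that the chords are at distance at least $cr/M_l\gg D$. In all remaining cases the distance is at least a fixed multiple of the length of the longer segment.

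(ii) The two forces on an interior spike of a segment cancel. At a vertex of a polytope, edges in tension exert the force $\psi(d)\sum_{b\sim a}(\theta_b-\theta_a)/\ell=-\omega\psi(d)\theta_a$, and edges in compression exert the opposite force. In both cases the spoke balances it, since $\psi(d')=\omega\psi(d)$. At an apex use \eqref{starforce} and $\sum\tilde b_i\tilde L_i\tilde e_i=0$.

(iii) Let $\xi\in\cK^\perp$ and $|\mathcal A\xi|\le1$. By \eqref{dphi} the second differences of $\xi$ along each segment are $O(r^C)$. So $\xi$ differs by $O(r^C)$ from the affine interpolation of its values at the ends $a,b$. Suppose the segment has length $L$, direction $e$ and bond length $d$. Up to $O(r^C)\psi(d)$, its contribution to the linearized force at $a$ is
\[
\pm\frac{\psi(d)}L\big(\mathrm{Id}-\Lambda(d)\,e\otimes e\big)(\xi_b-\xi_a),
\]
with the plus sign for tension. We bound $\xi$ at the new ends, one generation at a time. Up to scalar factors whose moduli lie between $r^{-C}$ and $r^C$, the matrices to be inverted are:
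\begin{itemize}
\item $H$ on $\cK_0^\perp$ for the core;
\item $K-\kappa(1+\vartheta)S$ for the $j$th layer, where $\vartheta=R_{j-1}/(md')\asymp r^{\nu_{j-1}-\nu_j}$;
\item $\sum b_ie_i\otimes e_i+o(1)$ for a star.
\end{itemize}
Here $\Lambda=\Lambda(d)$ and $\Lambda'=\Lambda(d')$. Chords have no new ends. Lemma~\ref{det} and \eqref{starinv} bound the inverses by $r^C$. The number of generations is bounded, so $|\xi|\le r^C$.
\end{proof}

\section{Normalized solutions in general domains}

\subsection{Nonexistence}
For $u\in H^1_0(\Om)$ which is locally in $W^{2,k}$ up to the boundary for all finite $k$, consider the symmetric tensor
\[
T=\big(\tfrac12|\nabla u|^2+\tfrac\la2u^2-F(u)\big)\mathrm{Id}-\nabla u\otimes\nabla u\in L^1(\Om).
\]
It satisfies $\operatorname{div}T=(-\Delta u+\la u-f(u))\nabla u$, and $T\n=-\frac12|\nabla u|^2\n$ on $\partial\Om$. Hence, for $X\in\mathfrak g$ and $\chi\in C_c^\infty(\R^N)$,
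\begin{equation}\label{poh}
-\int_\Om\chi\,X\cdot\operatorname{div}T=\frac12\int_{\partial\Om}\chi|\nabla u|^2X\cdot\n+\int_\Om\nabla\chi\cdot TX .
\end{equation}
If $\chi=\chi_0(\cdot/L)$ with a cut-off function $\chi_0$ equal to $1$ near $0$, then $|X||\nabla\chi|\le C$. So the last term tends to zero as $L\to\infty$. The next lemma is the argument of \cite{EL}.

\begin{lemma}\label{non}
If $(K)$ fails, then \eqref{eq} has only the trivial solution, for every $\la\in\R$.
\end{lemma}

\begin{proof}
Solutions have the above regularity because $q<2^*$. If $X$ violates $(K)$, then \eqref{poh} gives $\nabla u=0$ on the nonempty open part of $\partial\Om$ where $X\cdot\n>0$. The extension of $u$ by zero solves the equation across this part. Unique continuation gives $u\equiv0$.
\end{proof}

\subsection{Reduction to the forces between the spikes}
From now on assume $(K)$. Let $U$ be the positive radial $H^1$ solution of $-\Delta U+U=U^{q-1}$ in $\R^N$. The kernel of $-\Delta+1-(q-1)U^{q-2}$ in $H^1(\R^N)$ is spanned by the derivatives $\partial_jU$; see \cite{Kw} and \cite[Lemma 4.2]{NT}. Put $f_\la(v)=\la^{-\frac{q-1}{q-2}}f(\la^{\frac1{q-2}}v)$. By $(f_0)$, as $\la\to\infty$,
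\[
|f_\la'(v)|\le C(|v|^{p-2}+|v|^{q-2}),\qquad f_\la'(v)\to(q-1)|v|^{q-2}\ \text{ locally uniformly}.
\]
For large $\la$, the implicit function theorem for radial functions vanishing at infinity gives solutions $U_\la$ of $-\Delta v+v=f_\la(v)$. They depend continuously on $\la$ and converge uniformly to $U$. They are positive by the maximum principle. Fix $0<2\mu<\min\{1,p-2\}$. Comparison and the radial equation give, uniformly in $\la$,
\begin{equation}\label{tail}
|U_\la-A_\la G|+|\nabla(U_\la-A_\la G)|\le Ce^{-\mu|y|}G\quad\text{for }|y|\ge1,\qquad c\le A_\la\le C .
\end{equation}

For $|Z|\le\delta_0$ and $|t-1|\le\delta_1$ put
\[
\la=(tr)^2,\qquad\Om'=r\phi_{Z,t}^{-1}(\Om)=tr\,e^{-Z}\Om .
\]
If $v\in H_0^1(\Om')$ solves $-\Delta v+v=f_\la(v)$, then
\begin{equation}\label{scale}
u(x)=\la^{\frac1{q-2}}v(tr\,e^{-Z}x)
\end{equation}
solves \eqref{eq}. Consider the bounded open set
\[
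\mathcal O=\big\{(Z,t):\ |Z|<\delta_0,\ |t-1|<\delta_1,\ \operatorname{dist}(y_i^0,\R^N\setminus\Om')>4D\text{ for all }i\big\}.
\]
It contains $(0,1)$ for large $r$, since $D=o(r)$. Our parameters are $(Z,t)\in\overline{\mathcal O}$ and $y=y^0+\xi$, where $\xi\in\cK^\perp$ and $|\xi|\le\eta:=r^{-\log r}$. We write $\er$ for any quantity which is $O(\exp(-r^\gamma))$ for some $\gamma>0$, uniformly in the parameters. Note that $r^C\er$ is again of this kind.

Put
\[
U_i=U_\la(\cdot-y_i),\qquad w=\sum U_i,\qquad\varrho(z)=\min_i|z-y_i|,\qquad W=e^{-(1+\mu)\varrho}.
\]
Since the spikes are separated and $(G+|\nabla G|)*e^{-(1+\mu)|\cdot|}\le CU_\la$, we have
\begin{equation}\label{weights}
(G+|\nabla G|)*W\le Cw,\qquad w\le C(1+\varrho)^Ne^{-\varrho},\qquad w^{p-1}\le Ce^{-\mu\varrho}W .
\end{equation}
Let $\cR g\in H^1_0(\Om')$ solve $(-\Delta+1)\cR g=g$ in $\Om'$, and extend it by zero. By the maximum principle,
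\begin{equation}\label{max}
|\cR g|\le G*|g|,\qquad|\cR g-G*g|\le\sup_{\R^N\setminus\Om'}|G*g| .
\end{equation}
Fix a nonzero radially nonincreasing function $\zeta\in C_c^\infty(B_1)$, and put $\zeta_i=\zeta(\cdot-y_i)$. Then $\int\nabla U\otimes\nabla\zeta$ is a positive multiple of the identity.

\begin{lemma}\label{red}
For large $r$ there are $v=\cR g$ and vectors $\mathbf c_i\in\R^N$, depending continuously on $(\xi,Z,t)$, such that
\begin{equation}\label{proj}
g=f_\la(v)+\sum\mathbf c_i\cdot\nabla\zeta_i,\qquad\int v\nabla\zeta_i=0\quad(i\in I),
\end{equation}
and $|g-\sum\sigma_if_\la(U_i)|\le\er W$ in $\R^N$.
\end{lemma}

\begin{proof}
We use the norm $\|\varphi\|=\|\varphi/W\|_\infty$. Put $g^0=\sum\sigma_if_\la(U_i)$ and $v^0=\cR g^0$. Then $|v^0|\le Cw$. By \eqref{max}, $v^0=\sigma_iU_i+\er$ in the ball $|z-y_i|\le d_i/4$. Choose $\gamma'$ smaller than the exponents in this $\er$ and in Theorem~\ref{model}(i). Using this estimate where $\varrho\le r^{\gamma'}$ and \eqref{weights} elsewhere, we obtain
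\begin{equation}\label{err}
\|f_\la(v^0)-g^0\|+\max_i\Big|\int v^0\nabla\zeta_i\Big|=\er .
\end{equation}

We claim that the linear map
\[
(\varphi,\mathbf c)\mapsto\Big(\varphi-f_\la'(v^0)\cR\varphi-\sum\mathbf c_i\cdot\nabla\zeta_i,\ \Big(\int\cR\varphi\,\nabla\zeta_i\Big)_i\Big)
\]
has a uniformly bounded inverse, where $(\R^N)^I$ carries the maximum norm. By \eqref{weights},
\begin{equation}\label{gain}
|f'_\la(v^0)\cR\varphi|\le Ce^{-\mu\varrho}W\|\varphi\| .
\end{equation}
Together with local elliptic estimates, this shows that the map is a compact perturbation of the identity. So it suffices to prove an a priori bound. Suppose that along a sequence $r\to\infty$ we have $\|\varphi\|+\max|\mathbf c_i|=1$ while the images tend to zero. For any choice of indices $i=i(r)$, a subsequence of $(\cR\varphi)(\cdot+y_i)$ converges locally uniformly to an exponentially decaying function $h$, and $\mathbf c_i\to\mathbf c$, with
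\[
-\Delta h+h-(q-1)U^{q-2}h=\mathbf c\cdot\nabla\zeta,\qquad\int h\nabla\zeta=0 .
\]
Testing with $\nabla U$ gives $\mathbf c=0$, and nondegeneracy then gives $h=0$. Hence $\max|\mathbf c_i|\to0$, and $\cR\varphi\to0$ uniformly on $\{\varrho\le L\}$ for every $L$. Now \eqref{gain} gives $\|\varphi\|\to0$, a contradiction.

Write $g=g^0+\varphi$. The remainder $f_\la(v^0+\cR\varphi)-f_\la(v^0)-f_\la'(v^0)\cR\varphi$ has an arbitrarily small Lipschitz constant on a sufficiently small ball around $\varphi=0$. This follows from \eqref{weights} where $\varrho$ is large, and from the equicontinuity of the $f'_\la$ elsewhere. By \eqref{err} the contraction principle gives a solution with $\|\varphi\|=\er$, unique in that ball. Uniqueness and elliptic estimates give continuity in the parameters, in $L^2$ and in $C^1$ near the spikes.
\end{proof}

By \eqref{weights} we have $|v|\le Cw$ and
\begin{equation}\label{close}
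\Big|G*g-\sum\sigma_iU_i\Big|+\Big|\nabla\Big(G*g-\sum\sigma_iU_i\Big)\Big|\le\er w\quad\text{in }\R^N .
\end{equation}
By \eqref{max} we also have $|v-G*g|\le e^{-3D}$. In particular $\sigma_iv(\cdot+y_i)\to U$ in $C^1_{loc}$, uniformly in $i$. Define the force on the $i$th spike by
\[
P_i=\int(\mathbf c_i\cdot\nabla\zeta_i)\nabla v .
\]
Then $P_i=0$ implies $\mathbf c_i=0$. From now on $T$ is the tensor associated with $v$ and the equation $-\Delta v+v=f_\la(v)$, so that $\operatorname{div}T=\sum(\mathbf c_i\cdot\nabla\zeta_i)\nabla v$.

\begin{lemma}\label{force}
\begin{itemize}
\item[\rm(i)] $P_i=A_\la^2\,\psi(d_i)\big(\mathcal F_i(y)+\er\big)$.
\item[\rm(ii)] $\int_{\Om'}X\cdot\operatorname{div}T=\sum X(y_i)\cdot P_i$ for every $X\in\mathfrak g$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The vector $P_i$ is the flux of $T$ through the sphere $|z-y_i|=d_i/2$. On this sphere $w\le r^Ce^{-d_i/2}$. Put $G_k=G(\cdot-y_k)$ and $v_*=A_\la\sum\sigma_kG_k$. By \eqref{tail}, \eqref{close} and interior estimates for $v-G*g$, the function $v-v_*$ and its gradient are $\er e^{-d_i/2}$ on the sphere. Since $p>2$, the tensor $T$ differs there by $\er e^{-d_i}$ from
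\[
T_*=\tfrac12(|\nabla v_*|^2+v_*^2)\mathrm{Id}-\nabla v_*\otimes\nabla v_* .
\]
Write $v_*=A_\la(\sigma_iG_i+h)$, so that $(-\Delta+1)h=0$ inside the sphere. The part of $T_*$ quadratic in $h$ is divergence free. The part quadratic in $G_i$ has zero flux by symmetry. The mixed part has divergence $A_\la^2\sigma_i\nabla h(y_i)\delta_{y_i}$. Hence
\[
P_i=A_\la^2\sum_{k\ne i}\sigma_i\sigma_k\Phi(y_k-y_i)+\er e^{-d_i}.
\]
By Theorem~\ref{model}(i), the spikes other than the partners contribute $\er\psi(d_i)$.

(ii) Write $X(z)=X(y_i)+A(z-y_i)$. Differentiating the identity $A(z-y_i)\cdot\nabla\zeta_i=0$ in the direction $\mathbf c_i$ and integrating by parts, we get
\[
\int(\mathbf c_i\cdot\nabla\zeta_i)\,A(z-y_i)\cdot\nabla v=A\mathbf c_i\cdot\int v\nabla\zeta_i ,
\]
which vanishes by \eqref{proj}.
\end{proof}

For $X\in\mathfrak g$ let $\widetilde X\in\mathfrak g$ be its image under the similarity $x\mapsto tr\,e^{-Z}x$. Put
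\[
\mathcal M(X)=-\sum_i\widetilde X(y_i)\cdot P_i .
\]

\begin{lemma}\label{wall}
We have $\mathcal M=0$ on $\mathfrak h$. For large $r$, every $(Z,t)\in\partial\mathcal O$ with $|t-1|<\delta_1$ satisfies $\mathcal M(Z)>0$ for all $|\xi|\le\eta$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{poh} and Lemma~\ref{force}(ii). For the second it suffices to consider a sequence $r\to\infty$ along which $(Z,t)\to(Z_*,t_*)$. Then $\phi_{Z_*,t_*}(\cN)\subset\overline\Om$, and Lemma~\ref{cage} gives $|Z_*|<\delta_0$. So the least distance of a spike from $\partial\Om'$ is $4D+o(1)$, and the finite set $\Gamma=\phi_{Z_*,t_*}(\cN)\cap\partial\Om$ is not empty.

Take $\chi=\chi_0(\cdot/r)$, where $0\le\chi_0\le1$ and $\chi_0=1$ on a ball containing $\cN$ in its interior. On the support of $\chi$, the boundary $\partial\Om'$ is uniformly $C^2$ and has area $O(r^{N-1})$. On the part corresponding to a small fixed neighborhood of $\Gamma$, Lemma~\ref{cage}(ii) gives $\widetilde Z\cdot\n\ge cr$. The rest of this boundary and the support of $\nabla\chi$ are at distance at least $cr$ from all spikes. There $|v|+|\nabla v|\le e^{-cr}$. Thus \eqref{poh} yields
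\begin{equation}\label{lower}
\mathcal M(Z)\ge\int_{\partial\Om'}\chi|\nabla v|^2-e^{-cr}.
\end{equation}

Let $y_i$ be a spike closest to $\partial\Om'$, let $z$ be its nearest boundary point, and put $z^*=z+\n(z)$. By Lemma~\ref{cage}(ii), $y_i$ is an apex, and the distance to $\partial\Om'$ grows at a fixed rate along its legs. So $|z^*-y_i|=4D+O(1)$, while all other spikes are at distance at least $(4+c)D$ from $z^*$. Now \eqref{close} gives $|(G*g)(z^*)|\ge e^{-5D}$. On the other hand, $g=0$ outside $\Om'$, and $z^*$ has distance $1$ from $\Om'$. Green's formula therefore gives
\[
(G*g)(z^*)=-\int_{\partial\Om'}\chi\,G(\cdot-z^*)\,\partial_{\n}v+O(e^{-cr}).
\]
By the Cauchy--Schwarz inequality, $\int_{\partial\Om'}\chi|\nabla v|^2\ge e^{-11D}$. Since $D=o(r)$, the right side of \eqref{lower} is positive.
\end{proof}

\subsection{Proofs of Theorems \ref{main}, \ref{freq} and \ref{shape}}

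\begin{thm}\label{zero}
Let $r$ be large. Let $\Theta(\xi,Z,t)$ be a continuous real function of the parameters with $(t-1)\Theta>0$ for $|t-1|=\delta_1$. Then there are parameters with $\Theta=0$ for which \eqref{scale} is a sign-changing solution of \eqref{eq}.
\end{thm}

\begin{proof}
Define
\[
\Xi=\mathcal A^{-1}\Pi\Big(\frac{P_i}{A_\la^2\psi(d_i)}\Big)_{i\in I}\in\cK^\perp .
\]
The second derivatives of $\mathcal F$ are $O(r^C)$ for $|\xi|\le\eta$. By Theorem~\ref{model} and Lemma~\ref{force}(i),
\[
\Xi=\xi+O(r^C\eta^2)+\er=\xi+o(\eta).
\]
Hence $\Xi\cdot\xi>0$ for $|\xi|=\eta$. Identify $\mathcal M|_{\mathfrak m}$ with a vector in $\mathfrak m$. By Lemma~\ref{wall}, the linear homotopy from $(\Xi,\mathcal M|_{\mathfrak m},\Theta)$ to $(\xi,Z,t-1)$ has no zero on the boundary of $\{|\xi|<\eta\}\times\mathcal O$. Its Brouwer degree is $1$, so the first map has a zero.

At this zero $\mathcal M$ vanishes on $\mathfrak m\oplus\mathfrak h=\mathfrak g$. The numbers $d_i$ agree at all vertices of the core. So $\Xi=0$ means that, for some $Y\in\mathfrak g$, we have $P_a=Y(y_a^0)$ at these vertices and $P_i=0$ elsewhere. Choosing $\widetilde X=Y$ we get
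\[
\sum_aY(y_a)\cdot Y(y_a^0)=0 .
\]
The vertices of $\mathcal P$ span $\R^N$ affinely, so $|Y(y_a)-Y(y_a^0)|\le C\eta\max_b|Y(y_b^0)|$. It follows that $Y=0$. Thus all $P_i$ and all $\mathbf c_i$ vanish, and $v$ is a solution by \eqref{proj}. It changes sign because spikes of both signs occur.
\end{proof}

Recall that $\sigma_iv(\cdot+y_i)\to U$ locally and $|v|\le Ce^{-\varrho/2}$. Hence each spike contributes $\|U\|_2^2+o(1)$ to $\|v\|_2^2$. By \eqref{count}, uniformly in the parameters,
\begin{equation}\label{m}
\|u\|_2^2=(tr)^{-s_q}\,k_0r^s\big(\|U\|_2^2+o(1)\big),\qquad s_q:=N-\frac4{q-2}.
\end{equation}
By Lemma~\ref{cage}(i) we also have
\begin{equation}\label{balls}
\int_{B^l}u^2=(\rho_l+o(1))\|u\|_2^2 .
\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Part (i) is Lemma~\ref{non}. For (ii), note that $2+\frac4N<q<2^*$ means $0<s_q<2$. Take $s=s_q$ and $k_0=\al/\|U\|_2^2$. Then $\|u\|_2^2=\al t^{-s}+o(1)$ by \eqref{m}, and Theorem~\ref{zero} applies with $\Theta=\al-\|u\|_2^2$. For every large $r$ we obtain a solution of mass $\al$ with $\la\asymp r^2$. Using $\|\nabla v\|_2^2=\int(f_\la(v)v-v^2)$ and summing over the spikes as before, we find
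\[
E(u)=\frac{\la\al}{\|U\|_2^2}\Big(\frac12\|\nabla U\|_2^2-\frac1q\|U\|_q^q+o(1)\Big).
\]
By the Pohozaev identity the bracket tends to $\frac{N(q-2)-4}{4q}\|U\|_q^q>0$. So $E(u)\to\infty$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{freq}]
Clearly (iii) implies (ii), and (ii) implies (i) by Lemma~\ref{non}. Assume (i). Apply Theorem~\ref{zero} with $r=\sqrt\la$, $\Theta=t-1$, $s=1$ and $k_0=1,\dots,k$. By \eqref{m} the resulting solutions have distinct masses for large $\la$. The last assertion follows by scaling.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{shape}]
The measure $\rho$ is a weak limit of finite convex combinations $\sum\rho_l\delta_{x_l}$ with $x_l\in\Om$. For the $n$th combination, take disjoint balls $B^l\subset\Om$ of radius less than $1/n$ around the points $x_l$. By \eqref{balls} we can choose $r$ in the proof of Theorem~\ref{main} so large that $\la\ge n$, $E(u)\ge n$ and $\sum_l|\int_{B^l}u^2-\al\rho_l|\le1/n$. These solutions have the required limit.
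\end{proof}

\section{Normalized solutions in $\R^N$ with a potential}

\begin{proof}[\bf Proof of Theorem \ref{pot}]
Let $\vartheta$ be a smooth function, equal to $\pi$ near $0$ and to $0$ on $[1,\infty)$. For $0<\delta<\frac12$ put
\[
h(x)=x_1\cos\vartheta(|x|)+x_2\sin\vartheta(|x|),\qquad V(x)=\arctan\big(\delta h(x/\delta)\big).
\]
Since $h$ is a coordinate of a diffeomorphism, $\nabla V$ has no zero. Moreover $V=\arctan x_1$ outside $B_\delta$, and $|V|+|\nabla V|+|x\cdot\nabla V|\le C_0$ with $C_0$ independent of $\delta$.

Suppose $X\in\mathfrak g$ and $X\cdot\nabla V\ge0$. The affine function $X_1$ is nonnegative outside $B_\delta$ and nonpositive near $0$, so it vanishes. Every orbit of $X$ is either recurrent, or goes to infinity in both directions within a hyperplane $x_1=\mathrm{const}$. In both cases $V$, being monotone on the orbit, is constant on it. Thus $(K_V)$ holds.

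Let $(\la,u)$ solve \eqref{eqV}. The translation identity $\int u^2\partial_1V=0$ gives
\begin{equation}\label{conc}
0<\int_{B_1}u^2\le(2C_0+1)\int_{B_\delta}u^2 .
\end{equation}
The Nehari and Pohozaev identities give
\[
\Big(\frac Nq-\frac{N-2}2\Big)\int|u|^q=\int\big(\la+V+\tfrac12x\cdot\nabla V\big)u^2 .
\]
Hence $\la\ge-C_0$ and $\|u\|_{H^1}^2\le C(1+|\la|)\al$.

If $|u|^{q-2}\le\max\{\la,1\}$ in $B_1$, then $-\Delta|u|\le(2C_0+1)|u|$ there. The local maximum estimate gives $\int_{B_\delta}u^2\le C\delta^N\int_{B_1}u^2$, with $C$ independent of $\delta$. We fix $\delta$ so small that this contradicts \eqref{conc}. So there is $x_0\in B_1$ with $|u(x_0)|^{q-2}>\max\{\la,1\}$.

Suppose now that there is a sequence of solutions with $\al\to0$. If $\la$ were bounded along a subsequence, then $u\to0$ in $H^1$ and hence uniformly, which is impossible. So $\la=r^2\to\infty$. The function $v(y)=r^{-\frac2{q-2}}u(x_0+y/r)$ satisfies
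\[
-\Delta v+v+r^{-2}V(x_0+y/r)v=|v|^{q-2}v,\qquad|v(0)|\ge1,\qquad\|v\|_{H^1}^2\le Cr^{s_q},
\]
and $0<s_q<1$ by the assumption on $q$. Since $q<2^*$, the function $v$ is small at the center of every unit ball on which its $L^q$ norm is small. Thus $\|v\|_{L^q(B_1)}\ge c$, and interpolation between $L^2$ and $L^{2^*}$ gives $\int_{B_1}v^2\ge r^{-C}$.

Put $a=(1-s_q)/3$. The ball of radius $r^{1-a}$ contains at least $cr^{s_q+a}$ disjoint annuli of width $r^a$ centered at $0$. On one of them the $H^1$ norm of $v$ tends to zero. Therefore $-\Delta|v|+\frac12|v|\le0$ in this annulus, at distance at least $1$ from its boundary. By comparison, $|v|+|\nabla v|\le e^{-cr^a}$ on its middle sphere $\partial B_L$. Multiplying the equation by $\nabla v$ and integrating over $B_L$, we obtain
\[
r^{-3}\Big|\int_{B_L}v^2\,\nabla V(x_0+y/r)\,dy\Big|\le e^{-cr^a}.
\]
But $1\le L=o(r)$, so $\nabla V(x_0+y/r)=\nabla V(x_0)+o(1)$ in $B_L$, and $|\nabla V(x_0)|\ge c$. The left side is therefore at least $r^{-C}$. This contradiction completes the proof.
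\end{proof}

\end{document}
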